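\documentclass[11pt,a4paper,DIV=14]{scrartcl}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Self-adjointness and Weyl's law on arbitrary almost-Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Laplace-Beltrami operator on an almost-Riemannian surface, with no assumption on the singular set. We prove that it is essentially self-adjoint whenever the surface is complete. In the compact case we give a necessary and sufficient condition for the spectrum to be discrete, and we determine the order of growth of the counting function.

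For generic structures, tangency points included, we obtain a two-term Weyl law with leading term $E\log E$ and a power saving remainder. For every analytic structure with discrete spectrum, the counting function is asymptotic to $cE^\alpha\log^kE$ with $\alpha$ rational and $k\le2$. The exponent $\alpha$ is not controlled by Hausdorff dimensions. All these results hold in the presence of Aharonov-Bohm potentials.
\end{abstract}

\section{Introduction}

An almost-Riemannian surface carries local orthonormal frames that satisfy the H\"ormander condition but may become collinear. Outside the set $\cZ$ where they do, the frames define a Riemannian metric, whose area density blows up near $\cZ$. For a generic structure $\cZ$ is a smooth curve, transversal to the frames except at isolated tangency points \cite{ABS}. For an arbitrary one, $\cZ$ can have crossings, cusps, isolated points or infinitely many components.

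Boscain and Laurent \cite{BL} proved that the Laplace-Beltrami operator $\Delta$ is essentially self-adjoint and has discrete spectrum on compact orientable surfaces of step two, and they expected this to hold much more generally. Prandi, Rizzi and Seri \cite{PRS} extended both statements to any dimension, provided that $\cZ$ is a hypersurface without tangency points along which the determinant of the frame vanishes to constant order. Beschastnyi \cite{Bes} studied the domains of perturbations of $\Delta$ at tangency points. To our knowledge the self-adjointness of $\Delta$ has remained open there, even for generic surfaces.

The counting function
\[
N(E):=\#\{\text{eigenvalues of }-\Delta\text{ not exceeding }E,\text{ with multiplicity}\}
\]
was studied by Boscain, Prandi and Seri \cite{BPS}. By separation of variables they found a leading term $E\log E$ on the Grushin cylinder and on the Grushin sphere. They asked for a Weyl law on a general component $\Omega$ of the complement of $\cZ$, and for its relation with the Hausdorff dimensions of $\Omega$ and $\pa\Omega$. Chitour, Prandi and Rizzi \cite{CPR} obtained the leading term for a class of singular manifolds that contains the generic surfaces without tangency points. Metrics with a power singularity along a smooth boundary are treated in \cite{CDHT} for a constant power and in \cite{CDT} for a variable one. None of these results allows tangency points or singular points of $\cZ$. For sub-Laplacians defined by a \emph{smooth} measure, Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} proved a two-term heat trace expansion in the Grushin case and a power-logarithmic law in the analytic case. The singular area behaves differently: we shall see that it can change the exponent, and can even create essential spectrum.

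In this paper we treat all surfaces. Essential self-adjointness always holds (Theorem~\ref{thm:sa}). Discreteness and the size of $N(E)$ are decided by the areas of the Whitney balls of an auxiliary distance (Theorem~\ref{thm:order}). Exact asymptotics hold in the generic case, with two terms (Theorem~\ref{thm:two}), and in the analytic case (Theorem~\ref{thm:an}). Proposition~\ref{prop:torus} answers the question about Hausdorff dimensions in the negative.

The starting point is that the conformal structure extends across $\cZ$, however degenerate this set is. For the Grushin plane the relevant change of variables is well known, see e.g.\ \cite{Mey}. We combine it with several known techniques: the Agmon-Hardy approach to confinement of \cite{NN,PRS}, coverings adapted to a measure as in \cite{Roz,Wei}, Korevaar's test functions in the form given in \cite{GNY}, and integration of subanalytic functions, which was applied to sub-Laplacians in \cite{CHT}.

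\medskip
\textbf{Open problem.}
We do not obtain a Weyl law in dimension $n\ge3$, where it remains open in the presence of tangency points. Our method is two-dimensional, and Proposition~\ref{prop:3d} shows that Theorem~\ref{thm:sa} itself fails for every $n\ge3$.

\medskip
\textbf{Structure of the paper.}
The results are stated in Section~\ref{sec:results}. Those on smooth surfaces are proved in Section~\ref{sec:smooth}, the two-term law in Section~\ref{sec:two}, and those on analytic surfaces in Section~\ref{sec:an}.

\medskip
\textbf{Notation.}
The letters $c,C$ denote positive constants that may change from line to line and never depend on $E$. We write $a\asymp b$ if $ca\le b\le Ca$. Subanalytic means globally subanalytic.

\section{Setting and main results}\label{sec:results}

\begin{defi}
An \emph{almost-Riemannian structure} on a connected surface $M$ without boundary is a smooth morphism from a Euclidean vector bundle of rank two to $TM$, such that the images $(X_1,X_2)$ of the local orthonormal frames satisfy the H\"ormander condition. These images are the \emph{generating frames}, and $\cZ=\{\det(X_1,X_2)=0\}$ is the \emph{singular set}. The structure is \emph{non-degenerate} if $\det(X_1,X_2)$ has non-zero differential at each point of $\cZ$. It is \emph{analytic} if all the data are real-analytic.
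\end{defi}

Generic structures are non-degenerate, by the normal forms of \cite{ABS}. Non-degeneracy allows tangency points of any order.

Let $g$, $\omega$ and $\nabla$ be the Riemannian metric, area and gradient on $M\setminus\cZ$. Throughout, $\Omega$ is a non-empty union of connected components of $M\setminus\cZ$, and $A$ is a smooth real one-form on $\Omega$, with no condition near $\cZ$. We set
\[
\cE(u):=\int_\Omega|\nabla_Au|^2\,d\omega,\qquad |\nabla_Au|:=|du-iAu|_g,\qquad \|u\|^2:=\int_\Omega|u|^2\,d\omega .
\]
The magnetic Laplace-Beltrami operator $-\Delta_A$ is the operator on $C_c^\infty(\Omega)$ associated with $\cE$, and $\Delta=\Delta_0$.

\subsection{Self-adjointness of the Laplace-Beltrami operator}

\begin{theorem}[Quantum confinement]\label{thm:sa}
Let $M$ be an almost-Riemannian surface that is complete for the Carnot-Carath\'eodory distance. Then $\Delta_A$, with domain $C_c^\infty(\Omega)$, is essentially self-adjoint in $L^2(\Omega,d\omega)$.
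\end{theorem}

\subsection{Spectra of the Laplace-Beltrami operators}

In this subsection $M$ is compact, $\cZ\ne\emptyset$, and $A$ is closed, that is, an Aharonov-Bohm potential. The counting function $N(E)$ refers to $-\Delta_A$ on $\Omega$.

Fix a smooth positive density $\mu$ on $M$ and let $F:=d\mu/d\omega$. Then
\[
g_0:=F^2g=\mu(X_1,\cdot)^2+\mu(X_2,\cdot)^2
\]
extends to a smooth semi-definite tensor on $M$. We shall see that its length distance $d_0$ induces the topology of $M$. Let $B(q,r)$ denote the balls of $d_0$, and put
\[
\delta(q):=d_0(q,\cZ),\qquad v(q):=\omega\big(B(q,\delta(q)/2)\big),\qquad V(E):=\omega\{q\in\Omega\mid v(q)\ge1/E\}.
\]

\begin{theorem}[Smooth case]\label{thm:order}
The spectrum of $-\Delta_A$ is discrete if and only if
\begin{equation}\label{eq:D}
v(q)\to0\quad\text{as }\delta(q)\to0,\ q\in\Omega .
\end{equation}
In this case there is a constant $C$, independent of $A$, such that
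\[
C^{-1}E\,V(E/C)\le N(E)\le CE\,V(CE)\qquad\text{for all }E\ge1 .
\]
\end{theorem}

If the structure is non-degenerate, let $\sigma$ be the weak limit of $\eps^{-1}\mu|_{\Omega\cap\{F<\eps\}}$ as $\eps\to0$. It is a finite measure on $\pa\Omega$, in which an arc counts twice if $\Omega$ lies on both of its sides. The \emph{renormalised area} is
\[
\cV:=\lim_{\eps\to0}\Big(\omega(\Omega\cap\{F>\eps\})+\sigma(\pa\Omega)\log\eps\Big)-\int_{\pa\Omega}\log|\nabla F|\,d\sigma .
\]
The integral converges because $|\nabla F|$ vanishes on $\cZ$ only at the tangency points, and to finite order. Neither $\sigma$ nor $\cV$ depends on $\mu$.

\begin{theorem}[Non-degenerate case]\label{thm:two}
If the structure is non-degenerate, then the spectrum is discrete and there is $\theta>0$ such that, as $E\to+\infty$,
\[
N(E)=\frac{\sigma(\pa\Omega)}{8\pi}E\log E+\Big(\cV+\big(\gamma-\log2-\tfrac12\big)\sigma(\pa\Omega)\Big)\frac E{4\pi}+O(E^{1-\theta}),
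\]
where $\gamma$ is Euler's constant.
\end{theorem}

\begin{remark}
On the Grushin hemisphere $\sigma(\pa\Omega)=2\pi$ and $\cV=0$. We thus recover the two terms $\frac E4\log E+(\gamma-\log2-\frac12)\frac E2$ found in \cite{BPS}. For that example the explicit spectrum gives the remainder $O(\sqrt E)$. We make no attempt to optimise $\theta$.
\end{remark}

\begin{theorem}[Analytic case]\label{thm:an}
If the structure is analytic and the spectrum is discrete, then there are $c>0$, a rational number $\alpha\ge1$ and $k\in\{0,1,2\}$, with $(\alpha,k)\ne(1,0)$, such that
\[
N(E)\sim c\,E^\alpha\log^kE\qquad\text{as }E\to+\infty .
\]
They do not depend on $A$, and $(\alpha,k)$ is determined by $V(E)\asymp E^{\alpha-1}\log^kE$.
\end{theorem}

\subsection{Additional results on Hausdorff dimensions and on higher dimensions}

\begin{proposition}\label{prop:torus}
Let $1\le r\le s$ be integers. On $(\bR/2\pi\bZ)^2$ consider the frame
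\[
X_1=\pa_x,\qquad X_2=\sin x\,\big((\sin x-\sin^ry)^2+\sin^{2s}y\big)\,\pa_y,
\]
and let $\Omega=\{0<x<\pi\}$. The structure has step four, $\cZ$ consists of two circles transversal to $X_1$, and both $\Omega$ and $\pa\Omega$ have Hausdorff dimension $2$ for the Carnot-Carath\'eodory distance. If $s\ge3r$, the spectrum is not discrete. If $s<3r$, it is discrete and
\[
N(E)\sim c\,E^{(4r-1)/(3r-s)} .
\]
\end{proposition}

Thus the exponent can be arbitrarily large while the Hausdorff dimensions and the step stay fixed, although the operator is always essentially self-adjoint. Moreover, the discreteness proved in \cite{BL,PRS} does not extend to all structures whose singular set is a smooth curve.

\begin{proposition}\label{prop:3d}
For every $n\ge3$ there is a compact $n$-dimensional almost-Riemannian manifold on which $\Delta$ is not essentially self-adjoint.
\end{proposition}

\begin{proof}
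By taking products with flat tori we may assume $n=3$. On a compact quotient of the Heisenberg group take the frame $\pa_1-\frac{x_2}2\pa_z$, $\pa_2+\frac{x_1}2\pa_z$, $f\pa_z$, where $f=x_1^2+x_2^2+z^2$ near the origin and $f>0$ elsewhere. Put $\xi=(x_1^2+x_2^2)/4$, so that $f=4\xi+z^2$. On functions of $(\xi,z)$ the volume is $4\pi f^{-1}d\xi\,dz$, and
\[
|\nabla u|^2=\xi(u_\xi^2+u_z^2)+f^2u_z^2,\qquad
\Delta u=f\pa_\xi(\xi f^{-1}u_\xi)+f\pa_z(\xi f^{-1}u_z)+f\pa_z(fu_z).
\]
Let $\rho^2=\xi^2+z^2$ and $u=\log\rho$. Then $\Delta u=-z^2\xi/(f\rho^2)+f\pa_z(fu_z)$ is bounded near the origin, since $4\xi\le f\le5\rho$ there. After a cut-off, $u$ and $\Delta u$ are therefore square-integrable. On the other hand $\int\xi f^{-1}\rho^{-2}d\xi\,dz=\infty$, so $u$ has infinite energy. Hence the domain of the adjoint is larger than that of the Friedrichs extension.
\end{proof}

In this example $\cZ$ is not a hypersurface, so the conjecture of \cite{BL}, in the form recalled in \cite{PRS}, is not contradicted as far as self-adjointness is concerned.

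\section{Proofs of the results on smooth surfaces}\label{sec:smooth}

Let $\cH$ be the completion of $C_c^\infty(\Omega)$ for the norm $(\cE(u)+\|u\|^2)^{1/2}$. It is stable under multiplication by bounded locally Lipschitz functions on $\Omega$ with bounded gradient. Since $|\nabla|u||\le|\nabla_Au|$, it suffices to prove Hardy inequalities for $A=0$.

For $U\subset\Omega$ we write $N^D(U,E)$ and $N^N(U,E)$ for the min-max counting functions of $\cE$ on $U$, with Dirichlet or Neumann conditions on $\pa U\setminus\cZ$. On $\cZ$ the condition is always Dirichlet. We use bracketing, and the following consequence of the IMS formula: if $\sum\chi_i^2=1$, $\chi_i$ vanishes outside $U_i$ and $\sum|\nabla\chi_i|^2\le G$, then
\begin{equation}\label{eq:IMS}
N(E)\le\sum_iN^D(U_i,E+G).
\end{equation}
A closed $A$ will be removed by a gauge transformation on simply connected sets without further mention.

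\subsection{Conformal coordinates}

Fix a smooth Riemannian metric $g_1$ on $M$, analytic if the structure is, and let $d_1$ be its distance. The morphism defining the structure has rank one on $\cZ$, so near $\cZ$ its singular values are distinct. Hence near $\cZ$ there is a generating frame, unique up to signs, in which $X_1$ is $g_1$-orthogonal to $X_2$ and longer than it. We call the integral curves of $X_1$ \emph{leaves}. Straightening $X_1$ gives \emph{adapted charts} $(x,y)$, in which
\begin{equation}\label{eq:adapted}
X_1=\pa_x,\qquad X_2=f\,(\pa_y+\beta\pa_x),\qquad d\omega=\frac{dx\,dy}{|f|},\qquad F\asymp|f|,
\end{equation}
with $f$ and $\beta$ smooth. Such charts obviously exist away from $\cZ$ too. A change of variable $x\mapsto x-\varphi(y)$ preserves \eqref{eq:adapted}.

The vector fields whose $\pa_y$ component lies in the ideal generated by the $\pa_x^jf$, $j\ge0$, form a Lie algebra. By the H\"ormander condition the \emph{order}
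\[
m(p):=\min\{j\mid\pa_x^jf(p)\ne0\}
\]
is therefore finite. It does not depend on the adapted chart. In a small chart centred at $p$ we have $|\pa_x^mf|\ge c$ with $m=m(p)$. So $f(\cdot,y)$ has at most $m$ zeros, and
\begin{equation}\label{eq:vdc}
\int_J|f(x,y)|\,dx\ge c|J|^{m+1}\qquad\text{for every interval }J.
\end{equation}
Define
\[
\xi(x,y):=\int_0^x|f(s,y)|\,ds,\qquad \Phi:=(\xi,y),\qquad b:=\pa_y\xi+\beta|f| .
\]
The function $\xi$ is $C^1$, the map $\Phi$ is a homeomorphism and a diffeomorphism off $\cZ$, and $|b|\le C(|x|+|f|)$. Since $X_1=|f|\pa_\xi$ and $X_2=f(\pa_y+b\pa_\xi)$ in the new coordinates,
\begin{equation}\label{eq:conf}
f^2g=(d\xi-b\,dy)^2+dy^2,\qquad
|\nabla u|^2d\omega=\big(|u_\xi|^2+|u_y+bu_\xi|^2\big)d\xi\,dy,\qquad
d\omega=\frac{d\xi\,dy}{f^2}.
\end{equation}
Thus $\Phi$ is locally bi-Lipschitz from $d_0$ to the Euclidean distance, and $\omega_0:=F^2\omega$ is comparable to $d\xi\,dy$. If $M$ is compact and $m$ is the maximal order, it follows that
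\begin{equation}\label{eq:metric}
\omega_0(B(q,r))\asymp r^2\quad(r\le1),\qquad c\,d_1^{\,m+1}\le d_0\le C\,d_1 .
\end{equation}

\subsection{Self-adjointness}

Let $u\in L^2(\Omega,d\omega)$ satisfy $\Delta_Au=u$. It is smooth in $\Omega$, and we have to show that it vanishes. Let $\cK$ be the set of $p\in M$ for which there is no $\chi\in C_c^\infty(M)$ with $\chi(p)\ne0$ and $\chi u\in\cH$. This is a closed subset of $\cZ$.

Let $\phi$ be a real bounded function, locally Lipschitz in $\Omega$, with bounded gradient and with compact support in $M\setminus\cK$. By a partition of unity, $u$ coincides near this support with the limit in $\cH$ of some $u_n\in C_c^\infty(\Omega)$. Testing the equation with $\phi^2u_n$, we get $\phi u\in\cH$ and
\begin{equation}\label{eq:agmon}
\cE(\phi u)+\|\phi u\|^2=\int|\nabla\phi|^2|u|^2\,d\omega .
\end{equation}

\begin{lemma}\label{lem:remove}
Let $U$ be a neighbourhood of $p\in\cZ$ and let $t\ge0$ be continuous on $U$ and zero on $\cK\cap U$. Suppose that on $U\setminus\cZ$ the function $t$ is positive and locally Lipschitz, with bounded gradient, and that
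\begin{equation}\label{eq:hardyt}
\kappa\int\frac{|\nabla t|^2}{t^2}|\psi|^2\,d\omega\le\cE(\psi)+C\|\psi\|^2\qquad\text{for all }\psi\in C_c^\infty(U\cap\Omega).
\end{equation}
Let $\chi\in C_c^\infty(U)$ be real with $\chi(p)\ne0$. If $\kappa>1$, or if $\kappa=1$ and $|g(\nabla t,\nabla\chi)|\le Ct$, then $p\notin\cK$.
\end{lemma}

\begin{proof}
For $0<2\eta<\eps$ let $G(t)=\min\{1,\ t/\eps,\ 2(t-\eta)_+/\eps\}$ and $\phi=\chi G(t)$. We have $0\le tG'\le2$. In both cases of the statement,
\begin{equation}\label{eq:gradphi}
|\nabla\phi|^2\le\kappa\chi^2G'^2|\nabla t|^2+C,
\end{equation}
with $C$ independent of $\eta$ and $\eps$. By Fatou's lemma \eqref{eq:hardyt} applies to $\phi u$, and \eqref{eq:agmon} gives
\[
\int\chi^2|u|^2|\nabla t|^2\big(G^2/t^2-G'^2\big)\,d\omega\le C .
\]
The bracket equals $t^{-2}$ for $t>\eps$, is at least $-4\eps^{-2}$ for $\eta<t<2\eta$, and vanishes otherwise. Letting $\eta\to0$ and then $\eps\to0$, we find $\int\chi^2|u|^2|\nabla t|^2t^{-2}d\omega<\infty$. By \eqref{eq:agmon} and \eqref{eq:gradphi}, the functions $\phi u$ are then bounded in $\cH$. They converge to $\chi u$ in $L^2$, so $\chi u\in\cH$.
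\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sa}]
Suppose that $\cK\ne\emptyset$, and choose $p\in\cK$ of minimal order $m\ge1$. In a small adapted chart $U$ centred at $p$ every point of $\cK$ has order exactly $m$. So $\cK\cap U$ lies in $\{\pa_x^{m-1}f=0\}$, which is a graph over $y$, and we may take this graph to be $\{x=0\}$. Note that $b$ is as small as we wish if $U$ is small. We reach a contradiction through Lemma~\ref{lem:remove} in each of three cases.

\textit{Case 1, $m=1$.}
Here $\cZ\cap U=\{x=0\}$, $|f|\asymp|x|$, $|\xi|\asymp x^2$ and $b=O(x)$. Let $t=|\xi|^{1/2}$. Then $|X_1t|=|f|/(2t)$ is bounded and $|X_2t|=|fb|/(2t)\le Ct$. The one-dimensional Hardy inequality gives
\[
\int\frac{|X_1t|^2}{t^2}|\psi|^2d\omega=\int\frac{|\psi|^2}{4\xi^2}\,d\xi\,dy\le\int|\psi_\xi|^2d\xi\,dy,
\]
so \eqref{eq:hardyt} holds with $\kappa=1$. If $\chi$ does not depend on $x$ near $x=0$, then $|g(\nabla t,\nabla\chi)|\le Ct$.

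In the other two cases $m\ge2$. Identify $\cK\cap U$ with a subset of the $y$-axis and let $d(y)=\dist(y,\cK)$. The functions $\pa_x^jf(0,y)$, $j<m$, vanish on $\cK$. By Taylor's formula and \eqref{eq:vdc},
\[
|f|\le C(|x|^m+d)\le C(|\xi|+d)^{2/3}.
\]
Hence, if $\rho\asymp|\xi|+d$ is a Lipschitz function of $(\xi,y)$, then $t=\rho^{1/3}$ has bounded gradient by \eqref{eq:conf}. Moreover
\begin{equation}\label{eq:ninth}
\frac{|\nabla t|^2}{t^2}\,d\omega=\frac{\rho_\xi^2+(\rho_y+b\rho_\xi)^2}{9\rho^2}\,d\xi\,dy .
\end{equation}

\textit{Case 2, $m\ge2$ and $df\ne0$ at some point of $\cK\cap U$.}
We may take this point as $p$. Then $\pa_yf(p)\ne0$, so after shrinking $U$ we have $\cK\cap U=\{p\}$, and $\cZ$ is a curve through $p$. Let $\rho=(\xi^2+y^2)^{1/2}$. Every small circle $\{\rho=\text{const}\}$ meets $\cZ$, so Wirtinger's inequality on these circles gives
\[
\frac14\int\frac{|\psi|^2}{\rho^2}\,d\xi\,dy\le\int\big(|\psi_\xi|^2+|\psi_y|^2\big)d\xi\,dy .
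\]
By \eqref{eq:conf} and \eqref{eq:ninth}, inequality \eqref{eq:hardyt} holds with $\kappa$ close to $9/4$.

\textit{Case 3, $m\ge2$ and $df=0$ on $\cK\cap U$.}
Let $\rho=|\xi|+d$ and fix $y$ with $d=d(y)>0$. Expanding $\int|\psi_\xi\mp\psi/(2\rho)|^2d\xi\ge0$ on the half-lines $\pm\xi>0$, we obtain
\[
\frac14\int\frac{|\psi|^2}{\rho^2}\,d\xi\le\int|\psi_\xi|^2d\xi+\frac{|\psi(0,y)|^2}{d}.
\]
For $0\le x\le d$ we have $|f|\le Cd^2$, by Taylor's formula at the nearest point of $\cK$, and so $\xi\le Cd^3$. Therefore
\[
|\psi(0,y)|^2\le\frac2d\int_0^d|\psi|^2dx+Cd^3\int|\psi_\xi|^2d\xi\le Cd\int|\psi|^2\frac{dx}{|f|}+Cd^3\int|\psi_\xi|^2d\xi .
\]
This shows that
\[
\frac14\int\frac{|\psi|^2}{\rho^2}\,d\xi\le(1+Cd^2)\int|\psi_\xi|^2d\xi+C\int|\psi|^2\frac{dx}{|f|}.
\]
For $d=0$ this follows from the usual Hardy inequality. The numerator in \eqref{eq:ninth} is at most $1+(1+|b|)^2$. Integrating in $y$, we get \eqref{eq:hardyt} with $\kappa$ close to $9/8$.

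We conclude that $\cK=\emptyset$. By completeness there are compactly supported functions $\phi_R$ of the Carnot-Carath\'eodory distance from a point such that $\phi_R\to1$ and $|\nabla\phi_R|\le1/R$. Then \eqref{eq:agmon} gives $\|\phi_Ru\|\le\|u\|/R$, and so $u=0$.
\end{proof}

\subsection{Discreteness and order of growth}

From now on $M$ is compact and $A$ is closed. We fix a finite adapted atlas and, for each point, a chart that contains a ball of fixed radius around it. For $q=(x_0,y_0)$ the rectangle
\[
R(q,r):=\{(x,y)\mid|y-y_0|<r,\ |\xi(x,y_0)-\xi(q)|<r\}
\]
lies between $B(q,cr)$ and $B(q,Cr)$. Choose small constants $\kappa\ll\kappa_1$ such that $R_q:=R(q,\kappa_1\delta(q))$ satisfies
\[
B(q,2\kappa\delta(q))\subset R_q\subset B(q,\delta(q)/4).
\]
Take a maximal family of points $q_j\in\Omega$ for which the balls $B(q_j,\kappa\delta(q_j)/4)$ are disjoint. The Whitney balls $W_j:=B(q_j,\kappa\delta(q_j))$ cover $\Omega$, and by \eqref{eq:metric} the balls $B(q_j,\delta(q_j)/2)$ have bounded overlap. For $D\subset\Omega$ we set
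\[
w_j:=\omega(W_j),\qquad\Sigma(E):=\sum_{w_j\ge1/E}w_j,\qquad V_D(E):=\sum_{W_j\cap D\ne\emptyset,\ v(q_j)\ge1/E}v(q_j).
\]
Let $w_j^*$ be the largest $w_i$ such that $W_i$ meets $B(q,\delta(q)/2)$ for some $q\in W_j$. Each $j$ is related in this way to boundedly many $i$, and conversely. So $w_j\le v\le Cw_j^*$ on $W_j$. It follows that \eqref{eq:D} is equivalent to $w_j\to0$, and that
\begin{equation}\label{eq:equiv}
\Sigma(E)\le CV(E),\qquad V(E)+V_\Omega(E)\le C\,\Sigma(CE).
\end{equation}

\begin{lemma}\label{lem:harnack}
Assume \eqref{eq:D}. Then $\delta^2/F\to0$ as $\delta\to0$ in $\Omega$, and $|f(x,y)|\asymp|f(x,y_0)|$ on $R_q$, uniformly in $q=(x_0,y_0)\in\Omega$.
\end{lemma}

\begin{proof}
Let $\delta=\delta(q)$. The coordinate square of half-side $c\delta$ centred at $q$ lies in $B(q,\delta/2)$, so $f$ has constant sign on it. Taylor's formula then gives $|df(q)|\le C(|f(q)|/\delta+\delta)$. Hence $|f|\le C(|f(q)|+\delta^2)$ on the square, and
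\[
v(q)\ge\frac{c\,\delta^2}{|f(q)|+\delta^2}.
\]
This proves the first claim. It follows that $\delta^2\le C|f|$ and $|\pa_y\log|f||\le C/\delta$ throughout $\Omega$, which gives the second.
\end{proof}

\begin{lemma}\label{lem:hardy}
Assume \eqref{eq:D}. Then $M\setminus\Omega$ has no isolated points, and
\[
\int_\Omega\delta^{-2}|u|^2\,d\omega_0\le C\big(\cE(u)+\|u\|^2\big)\qquad\text{for all }u\in\cH .
\]
\end{lemma}

\begin{proof}
We claim that, if $K$ is large and $r$ is small, every annulus $\{r\le d_0(p,\cdot)\le Kr\}$ with $p\notin\Omega$ meets $M\setminus\Omega$. Suppose that one of them lies in $\Omega$. Then $B(p,r)$ contains a point $(x',y')\in\cZ$. Let $s=\sqrt K\,r$ and $q^\pm=(x',y'\pm s)$. If $K$ is large enough, these two points can be joined within the annulus and the chart, and $\delta(q^\pm)\asymp s$. So $f(q^+)$ and $f(q^-)$ have the same sign, while their sum is $O(s^2)$ because $f(x',y')=0$. Thus $F(q^+)\le C\delta(q^+)^2$, which contradicts Lemma~\ref{lem:harnack} for small $r$.

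We now use the following theorem \cite{Anc,KS}. Let $G\subset\bR^2$ be an open set whose complement is unbounded and uniformly perfect, meaning that for some $K$ it meets every annulus $\{r\le|z-p|\le Kr\}$ with $p\notin G$ and $r>0$. Then
\[
\int_G\frac{|\psi|^2}{\dist(\cdot,\pa G)^2}\le C\int_G|d\psi|^2\qquad\text{for }\psi\in C_c^\infty(G).
\]
By the claim this applies to $G=\Phi(\Omega\cap U)$ when $\Phi(U)$ is a small disc. Since $\dist(\cdot,\pa G)\le C\delta$, the lemma follows from \eqref{eq:conf} and a smooth partition of unity on $M$.
\end{proof}

\begin{proposition}\label{prop:split}
Assume \eqref{eq:D}. For every Borel set $D\subset\Omega$ and every $E>0$ there is a subspace of $\cH$, of codimension at most $CE\,V_D(CE)$, on which
\[
E\int_D|u|^2\,d\omega\le\cE(u)+\|u\|^2 .
\]
In particular $N^D(D,E)\le CE\,V_D(CE)$ for $D$ open and $E\ge1$.
\end{proposition}

\begin{proof}
We first show that, after imposing at most $CE\,v(q)$ linear conditions on $u$,
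\begin{equation}\label{eq:local}
E\int_{R_q}|u|^2d\omega\le\int_{R_q}|\nabla_Au|^2d\omega+\int_{R_q}\delta^{-2}|u|^2d\omega_0 .
\end{equation}
In the coordinates $\zeta=\xi(x,y_0)$ and $y$, the rectangle $R_q$ is a square $J\times I$ of side comparable to $\delta(q)$. By Lemma~\ref{lem:harnack}, up to bounded factors, the energy is the Euclidean one, $d\omega_0=d\zeta\,dy$, and $d\omega=d\nu(\zeta)\,dy$ for a measure $\nu$ with positive density. On a subsquare $Q=J'\times I'$ of side $\ell$, the trace inequality on the segments $\{\zeta\}\times I'$ gives
\[
\int_Q|u|^2d\nu\,dy\le C\,\ell\,\nu(J')\int_Q\big(|u_\zeta|^2+|u_y|^2+\ell^{-2}|u|^2\big)d\zeta\,dy .
\]
If $u$ has zero Lebesgue mean on $Q$, the last term can be dropped by Poincar\'e's inequality.

Let $c_0$ be a small constant. If $|J|\nu(J)\le c_0/E$, we take $Q=R_q$ and obtain \eqref{eq:local} with no conditions. Otherwise we cover $J$, with multiplicity at most two, by subintervals $J_i$ such that $|J_i|\nu(J_i)=c_0/E$. We cover each $J_i\times I$, again with multiplicity at most two, by at most $2|I|/|J_i|$ subsquares of side $|J_i|$. The total number of squares is at most $4c_0^{-1}E|I|\nu(J)\le CE\,v(q)$. Requiring zero mean on each of them gives \eqref{eq:local}.

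Now apply \eqref{eq:local}, with $E$ replaced by a large multiple of it, to all $q_j$ such that $W_j$ meets $D$. No condition is needed when $v(q_j)<1/(CE)$. Summing over $j$ and using the bounded overlap and Lemma~\ref{lem:hardy}, we get the first statement. The second follows by using it with $2E+2$ in place of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Under \eqref{eq:D} the sums $V_\Omega(E)$ are finite. So Proposition~\ref{prop:split} and \eqref{eq:equiv} give the discreteness of the spectrum and the upper bound.

For the rest we use \cite[Theorem~1.1]{GNY}. It states that if $\nu$ is a finite non-atomic measure on a compact doubling metric space $X$, then for each $n$ there are $n$ annuli $\{r_i\le d(a_i,\cdot)<R_i\}$, each of measure at least $c\,\nu(X)/n$, such that the annuli $\{r_i/2\le d(a_i,\cdot)<2R_i\}$ are disjoint. Here $c$ depends only on the doubling constant.

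Apply this to $(M,d_0)$ and $\nu=\omega|_{W_j}$. Take the piecewise linear functions of $d_0(a_i,\cdot)$ that equal one on the small annuli and vanish outside the large ones. Multiply them by the analogous cut-off between $W_j$ and $2W_j:=B(q_j,2\kappa\delta(q_j))$, and by a gauge factor on $R_{q_j}$. The energy is the same for $g$ and for $g_0$, so by \eqref{eq:metric} it is bounded for all these functions. We have thus found $n$ functions, vanishing outside disjoint subsets of $2W_j$, with Rayleigh quotients at most $Cn/w_j$.

The balls $2W_j$ split into a bounded number of families of disjoint balls. If \eqref{eq:D} fails, then $w_j\ge c$ for infinitely many $j$ in one family. Taking $n=1$ shows that the essential spectrum is not empty. If \eqref{eq:D} holds, take $n=\lfloor Ew_j/C\rfloor$ and the best family. This gives $N(E)\ge cE\,\Sigma(E/C)$, and we conclude by \eqref{eq:equiv}.
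\end{proof}

\section{Proof of the result on non-degenerate surfaces}\label{sec:two}

\subsection{Separation of variables}

Let $P$ be a real polynomial with no root in the bounded open interval $J$. For $\eta\ge0$ consider the form
\[
\cE_\eta(u):=\int_J\Big(\frac{|u'|^2}{|P|}+\eta^2|P||u|^2\Big)dx\qquad\text{in }L^2\Big(J,\frac{dx}{|P|}\Big).
\]
We impose Dirichlet conditions at the endpoints that are roots, and conditions of type $\#\in\{D,N\}$ at the other endpoints. Let $n^\#(J;\eta,E)$ be the counting function, and
\[
S^\#(J,E):=\int_0^\infty n^\#(J;\eta,E)\,d\eta .
\]
Suppose that $|P|$ is monotone on an interval $J'\subset J$, and let $x_{J'}$ be the endpoint of $J'$ where $|P|$ is smaller. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:mono}
\int_{J'}\frac{|u-u(x_{J'})|^2}{|P|}\,dx\le|J'|^2\int_{J'}\frac{|u'|^2}{|P|}\,dx .
\end{equation}
Cutting $J$ into such intervals of length less than $E^{-1/2}$, we see that $n^\#(J;0,E)\le C(1+|J|\sqrt E)$, where $C$ depends only on the degree of $P$.

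For the frame $(\pa_x,P(x)\pa_y)$ on a rectangle $J\times I$, the Fourier modes in $y$ correspond to $\eta\in\pi\bZ/|I|$. Since $n^\#$ is non-increasing in $\eta$, we get
\begin{equation}\label{eq:sep}
N^\#(J\times I,E)=\frac{|I|}\pi S^\#(J,E)+O(1+|J|\sqrt E).
\end{equation}

\begin{lemma}\label{lem:grushin}
If $P(x)=x$ and $R:=s\sqrt E\ge2$, then
\[
S^D((0,s),E)=\frac E4\Big(\log R+\gamma-\log2-\tfrac12+O(R^{-1/2})\Big).
\]
\end{lemma}

\begin{proof}
By scaling we may take $E=1$ and $s=R$. The operator is unitarily equivalent to $-\pa_x^2+\frac34x^{-2}+\eta^2x^2$ on $(0,R)$. On the whole half-line its eigenvalues are $4n\eta$, $n\ge1$, see \cite{BPS}. Write $n(\eta)=n^D((0,R);\eta,1)$.

If $\eta\ge2/R$, the potential exceeds $1$ for $x>R/2$. By localisation as in \eqref{eq:IMS},
\[
\lfloor(1-CR^{-2})/(4\eta)\rfloor\le n(\eta)\le\lfloor1/(4\eta)\rfloor .
\]
The asymptotics of the harmonic series then gives
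\[
\int_{2/R}^\infty n(\eta)\,d\eta=\tfrac14\big(\log(R/8)+\gamma-1\big)+O(1/R).
\]
If $\eta\le2/R$, we use bracketing on intervals of length about $\sqrt R$. On all but the first, $x^{-2}=O(1/R)$. Hence
\[
n(\eta)=\frac1\pi\int_0^R(1-\eta^2x^2)_+^{1/2}dx+O(\sqrt R).
\]
The integral of the main term over $0<\eta<1/R$ is $\frac1\pi\int_0^1\sqrt{1-t^2}\log(1/t)\,dt=\frac14(\frac12+\log2)$. Over $1/R<\eta<2/R$ it is $\frac14\log2$. Adding the three contributions gives the result.
\end{proof}

\subsection{The two-term Weyl law}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $m$ be the maximal order. By non-degeneracy $F\asymp d_1(\cdot,\cZ)\ge c\delta$. By \eqref{eq:vdc}, $\mu(B(q,r))\le Cr^{1+1/(m+1)}$. Hence
\begin{equation}\label{eq:vsmall}
v\le C\delta^{1/(m+1)},
\end{equation}
and the spectrum is discrete.

At a point of order $j\ge2$ the curve $\cZ$ is a graph $y=\varphi(x)$, with $\varphi$ vanishing to order exactly $j$. So there are finitely many such points. Let $T$ consist of them and of one more point on each component of $\cZ$. On $\cZ$ we have $|\nabla F|\ge c\,d_1(\cdot,T)^{m-1}$.

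We use four scales: $h=E^{-\theta_0}$, $s=h^{k_1}$, $\ell=s^{k_2}$ and $\ell'=\ell^2$. We choose first $k_1$ and then $k_2$ large, and finally $\theta_0>0$ so small that $\ell'^2\sqrt E\ge1$. The exponents denoted by $C$ below depend only on the structure.

\textit{Step 1, tangency points.}
Let $D$ be the set of points of $\Omega$ within $d_1$-distance $h$ of $T$, and let $D'$ be defined likewise with $2h$. Consider the balls $B(q_j,\delta(q_j)/2)$ counted in $V_{D'}(CE)$. By \eqref{eq:metric} they lie within $d_1$-distance $Ch^{1/(m+1)}$ of $T$, and by \eqref{eq:vsmall} they lie in $\{F\ge cE^{-m-1}\}$. They have bounded overlap. So Proposition~\ref{prop:split} gives
\begin{equation}\label{eq:step1}
N^D(D',2E)\le Ch^{1/(m+1)}E\log E .
\end{equation}

\textit{Step 2, collars.}
Remove from $\pa\Omega$ the $h/2$-neighbourhood of $T$. There remains a bounded number of arcs $I_i$, each listed once for every side on which $\Omega$ lies. Parametrise $I_i$ by $y$, with $dy=d\sigma$, and let $x$ be the time of the flow of $\pm X_1$ from $I_i$ into $\Omega$. For $0<x<h^C$ these are adapted coordinates, whose derivatives up to any fixed order are bounded by powers of $1/h$, and so are those of their inverses. In them $\sigma=dy/|\pa_xf|$ on $x=0$, and therefore
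\[
|f|=x\big(1+O(h^{-C}x)\big),\qquad\beta=O(h^{-C}),\qquad F=|\nabla F|(0,y)\,x\big(1+O(h^{-C}x)\big).
\]
The collars $\mathcal C_i=(0,s)\times I_i$ are disjoint. On them the energy and the norm agree, up to factors $1+O(h)$, with those of the frame $(\pa_x,x\pa_y)$. By \eqref{eq:sep} and Lemma~\ref{lem:grushin},
\begin{equation}\label{eq:step2}
N^D(\mathcal C_i,E)=\frac{|I_i|E}{4\pi}\Big(\log(s\sqrt E)+\gamma-\log2-\tfrac12\Big)+O(hE\log E).
\end{equation}
The same formula holds if the collar is enlarged by $\ell'$ on its side of $\cZ$.

\textit{Step 3, the remaining region.}
On $\mathcal O:=\Omega\setminus(D\cup\bigcup_i\mathcal C_i)$ we have $F\ge h^Cs$. Subdivide a fixed smooth triangulation of $M$ regularly into cells of size comparable to $\ell$. Let $Q$ be a cell that meets $\mathcal O$. On $Q$ and on its $C\ell'$-neighbourhood, $g$ agrees with a constant metric up to a factor $1+O(h)$.

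Tile the plane by squares of side $\ell'$ for this constant metric. Their $d_1$-diameter is $O(\ell')$. On each of them the Dirichlet and Neumann counting functions are $\frac{E}{4\pi}\ell'^2(1+O(1/(\ell'\sqrt E)))$. Bracketing gives
\begin{equation}\label{eq:step3}
N^D(Q,E)=\frac E{4\pi}\omega(Q)\big(1+O(h)\big),
\end{equation}
and the same holds for the $\ell'$-neighbourhood of $Q$. The boundary of $\mathcal O$ has bounded $g_1$-length, so the cells that meet it have total area $O(\ell h^{-C}/s)=O(h)$. Also $\omega(\mathcal O)=O(\log E)$.

\textit{Step 4, summation.}
For a lower bound on $N(E)$ we use Dirichlet bracketing with the collars and the cells contained in $\mathcal O$. For an upper bound we use \eqref{eq:IMS} with the $\ell'$-enlargements of $D$, of the collars and of the cells that meet $\mathcal O$. They have bounded overlap, so we can take $G=C\ell'^{-2}\le ChE$. By \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3},
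\[
N(E)=\frac E{4\pi}\Big(\omega(\mathcal O)+\sum_i|I_i|\big(\log(s\sqrt E)+\gamma-\log2-\tfrac12\big)\Big)+O\big(h^{1/(m+1)}E\log E\big).
\]
Here $\sum_i|I_i|=\sigma(\pa\Omega)+O(h)$.

To identify the constant, take $\eps=\ell$ in the definition of $\cV$. By the coarea formula this changes the limit by $O(\ell)$. The set $\Omega\cap\{F>\ell\}$ consists of $\mathcal O$, of a part of $D$ of area $O(h\log E)$, and of parts of the collars. By Step~2 the latter have areas $\int_{I_i}\log(s|\nabla F|/\ell)\,dy+O(h)$. The integral of $\log|\nabla F|$ over the removed arcs is $O(h\log E)$. Hence
\[
\cV=\omega(\mathcal O)+\sum_i|I_i|\log s+O(h\log E),
\]
and the theorem follows for any $\theta<\theta_0/(m+1)$.
\end{proof}

\section{Proofs of the results on analytic surfaces}\label{sec:an}

We shall approximate $N(E)$ by integrals of subanalytic functions and apply the following result, see \cite{CLR} and \cite{Par}. The integral of a bounded subanalytic function over a subanalytic family of bounded subsets of $\bR^n$ is a polynomial in subanalytic functions of the parameter and in their logarithms, of degree at most $n$ in the logarithms.

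Suppose that the parameter is $E\to+\infty$ and that $n\le2$. The function and the sets need only be bounded for each fixed $E$, since we can normalise them by subanalytic factors. By Puiseux expansion, a positive integral of this kind is then asymptotic to $cE^\alpha\log^kE$, with $\alpha$ rational and $k\le2$. The same holds for finite sums of such integrals.

\subsection{Two approximation lemmas}

\begin{lemma}\label{lem:loj}
If the structure is analytic and \eqref{eq:D} holds, then $v\le C\delta^\tau$ on $\Omega$ for some $\tau>0$.
\end{lemma}

\begin{proof}
In an analytic chart centred at a point of $\cZ$ the function $\xi$ is subanalytic, because it is a signed sum of values of a primitive of $f$ at $0$, at $x$ and at the roots in between. So the Euclidean distance from $\Phi(q)$ to $\Phi(\cZ)$ is subanalytic. It is comparable to $\delta$ near the centre of the chart, and in this proof we use it in the definition of $R_q$.

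Let $w(q)$ be the supremum of $|R'|/\sup_{R'}|f|$ over the coordinate rectangles $R'\subset R_q$. This function is subanalytic and at most $v(q)$. It thus tends to zero with $\delta$, and the \L ojasiewicz inequality gives $w\le C\delta^{2\tau}$ for some $\tau>0$.

By Lemma~\ref{lem:harnack}, on $R_q$ we have $c\delta^2\le|f|\le C$ and $|f(x,y)|\asymp|f(x,y_0)|$. Each set $\{x\mid2^i\le|f(x,y_0)|<2^{i+1}\}$ has a bounded number of components. Hence $\omega(R_q)\le Cw(q)\log(1/\delta(q))$ for small $\delta$. Finally, $B(q,\delta(q)/2)$ is covered by a bounded number of rectangles $R_{q'}$ with $\delta(q')\asymp\delta(q)$.
\end{proof}

\begin{lemma}\label{lem:semialg}
For every $m\ge1$ and $0<\eps<1/2$ there is $K>0$ with the following property. Consider the triples $(P,J,E)$ in which $P$ has degree $m$, each endpoint of $J$ is either a root of $P$ or at distance at least $2K/\sqrt E$ from all its complex roots, and $|J|\ge K/\sqrt E$ if neither endpoint is a root. There are a semialgebraic function $S_1\ge0$ of the triple, and a semialgebraic family of sets $J_2\subset J$ at distance at least $K/\sqrt E$ from the roots, such that
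\[
S^N(J,(1-\eps)E)\le\widetilde S(P,J,E):=S_1+\frac E4\int_{J_2}\frac{dx}{|P|}\le S^D(J,(1+\eps)E).
\]
\end{lemma}

\begin{proof}
By scaling we may take $E=1$. Let $J_1$ be the set of points of $J$ at distance less than $K$ from a complex root, together with the gaps of length less than $K$ between its components. It consists of at most $m$ intervals, of length at most $3mK$. The components of $J_2:=J\setminus J_1$ have length at least $K$.

\textit{Step 1, away from the roots.}
Let $J_3$ be the $\sqrt K$-neighbourhood of $J_2$ in $J$. On it $|P'/P|\le2m/K$, so $\int_{J_3}dx/|P|=(1+O(K^{-1/2}))\int_{J_2}dx/|P|$. If $|P|$ were equal to a constant $p$ on an interval of length $l$, we would have there
\[
S^\#=\frac1p\sum_j\Big(\lambda-\frac{\pi^2j^2}{l^2}\Big)_+^{1/2}=\frac{\lambda l}{4p}+O\Big(\frac1p\Big)\qquad\text{at any energy }\lambda\in[\tfrac12,2].
\]
Bracketing on intervals of length about $\sqrt K$ therefore shows that $S^D(J_2,\lambda)$ and $S^N(J_3,\lambda)$ are both $(1+O(K^{-1/2}))\frac\lambda4\int_{J_2}dx/|P|$. Moreover, by bracketing and by localisation at scale $\sqrt K$,
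\[
S^D(J,\lambda)\ge S^D(J_1,\lambda)+S^D(J_2,\lambda),\qquad S^N(J,\lambda-C/K)\le S^D(J_1,\lambda)+S^N(J_3,\lambda).
\]
Fix $K$ large. It then suffices to find a semialgebraic $S_1$ such that
\begin{equation}\label{eq:S1}
S^D(J_1,1-\eps/2)\le S_1\le S^D(J_1,1+\eps).
\end{equation}

\textit{Step 2, reduction to a matrix.}
Cut $J_1$ at the critical points of $P$, and cut each resulting interval into $n$ equal parts. For each part $I$ let $x_I$ be as in \eqref{eq:mono}, and let $M_I=\int_Idx/|P|$. By \eqref{eq:mono}, the norm of $u$ differs from
\[
\Big(\sum_IM_I|u(x_I)|^2\Big)^{1/2}
\]
by at most $3mKn^{-1}\cE_\eta(u)^{1/2}$. Here we omit the $I$ for which $x_I$ is an endpoint of $J_1$, since $u$ vanishes there. For large $n$, using this discrete norm thus affects the counting function no more than an arbitrarily small change of the energy level does, uniformly in $\eta$.

With the discrete norm we may minimise $\cE_\eta$ for given values at the nodes. In the variable $\int|P|\,dx$, the part $I$ has length $l_I=\int_I|P|\,dx$. If $u^\pm$ are the values at its endpoints, the minimum on $I$ is
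\[
\frac\eta2\coth\Big(\frac{\eta l_I}2\Big)|u^+-u^-|^2+\frac\eta2\tanh\Big(\frac{\eta l_I}2\Big)|u^++u^-|^2 .
\]
The nodes and the $l_I$ are semialgebraic. We replace $\tanh$, and $\coth=1/\tanh$ with it, by a piecewise linear function whose ratio to $\tanh$ is uniformly close to one on $(0,\infty)$. In Step~3 we replace the $M_I$ by semialgebraic functions with uniformly small relative error.

The counting function at level $1$ is then the number of non-positive eigenvalues of a matrix of bounded size, with entries semialgebraic in $(P,J,\eta)$. It lies between $n^D(J_1;\eta,1-\eps/2)$ and $n^D(J_1;\eta,1+\eps)$. Its integral $S_1$ over $\eta$ is a sum of lengths of bounded semialgebraic subsets of the line. So $S_1$ is semialgebraic and satisfies \eqref{eq:S1}.

\textit{Step 3, the masses.}
Say $I=[0,h]$ and $x_I=0$, with $P(0)>0$ and $P$ increasing on $I$. Let $d$ be the largest point of $I$ at which $P\le2P(0)$. We claim that
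\begin{equation}\label{eq:quad}
P(x)\ge c\,(x/d)^2P(0)\qquad\text{for }d\le x\le h,
\end{equation}
with $c$ depending only on $m$. We may assume $d<h$. If $P'(0)=0$, write $P-P(0)=x^2P_1$. By the equivalence of norms on polynomials of degree at most $m$,
\[
P(x)-P(0)=\max_{[0,x]}\,(P-P(0))\ge cx^2\max_{[0,x]}|P_1|\ge cx^2P_1(d)=c\,(x/d)^2P(0).
\]
If $P'(0)\ne0$, then $x_I$ is interior to an interval of monotonicity, and $0\le P\le P(0)$ on $[-h,0]$. Hence $|P'|\le CP(0)/h$ on $I$, so $d\ge ch$ and \eqref{eq:quad} is clear.

Now $M_I\ge d/(2P(0))$. By \eqref{eq:quad}, the part of the integral beyond $Ld$ is $O(M_I/L)$. Since $1/P$ is monotone, its Riemann sum with $L^2$ equal steps on $[0,\min(h,Ld)]$ approximates the rest within $O(M_I/L)$. For a fixed large integer $L$ this sum is the required semialgebraic function.
\end{proof}

\subsection{The power-logarithmic Weyl law}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
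In an adapted chart centred at a point of $\cZ$ of order $m$, the Weierstrass preparation theorem gives
\[
f=e(x,y)\prod_{j=1}^m(x-z_j(y)),\qquad e(0,0)\ne0 .
\]
On each side of $y=0$ the $z_j$ are convergent Puiseux series, with $z_j=O(|y|^{1/m})$ and $z_j'=O(|y|^{1/m-1})$. In particular there is a finite set $T\subset\cZ$, which we take to meet every component of $\cZ$, outside which $f$ is locally a unit times a power of $x-z(y)$, with $z$ real-analytic.

By Lemma~\ref{lem:hardy}, $M\setminus\Omega$ is infinite, and hence so is $\pa\Omega$. Thus $\Omega$ lies on one side of an arc of $\cZ\setminus T$, and $\omega(\Omega)=\infty$. Theorem~\ref{thm:order} then gives
\begin{equation}\label{eq:superlinear}
N(E)/E\to\infty .
\end{equation}
Fix a small $\eps>0$. From now on the constants may depend on $\eps$.

\textit{Step 1, boxes.}
Around the points of $T$ choose small disjoint boxes $(-a,a)\times(-a',a')$, with $a'$ so small that $|z_j|\le a/2$, and cut them along $y=0$. The rest of $\cZ$ consists of finitely many disjoint arcs transversal to the leaves. Around each arc take a thin box made of leaves, with the arc as $\{x=0\}$ and with $y$ chosen so that $|f|/|x|^m=1$ on the arc.

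We obtain finitely many disjoint boxes $(-a,a)\times(0,a')$ whose closures cover a neighbourhood of $\cZ$. In each of them $|f|$ agrees, up to a factor as close to one as we wish, with the modulus of
\[
P_y(x):=e_0\prod_j(x-z_j(y)),
\]
where $e_0$ is a constant and $z_j\equiv0$ in the boxes around arcs. Moreover $|f\beta|$ is as small as we wish. The part of $\Omega$ in the boxes is a finite union of strips $\Pi=\{0<y<a',\ x\in J_y\}$, where the endpoints of $J_y$ are consecutive elements among $\pm a$ and the real roots.

\textit{Step 2, truncation.}
Fix an integer $n_0>1/\tau$, with $\tau$ from Lemma~\ref{lem:loj}. Let $\Pi^E=\Pi\cap\{y>E^{-n_0}\}$, and let $D$ be the complement in $\Omega$ of the closures of all the $\Pi^E$. We claim that $V_D(CE)=O(1)$ for each fixed $C$.

Apart from a fixed compact subset of $\Omega$, the set $D$ lies in the layers $\{0\le y\le E^{-n_0}\}$ of the boxes. A ball $W_j$ counted in $V_D(CE)$ has $\delta(q_j)\ge cE^{-1/\tau}$. So if it meets a layer and $E$ is large, then $2W_j$ meets the segment $\{y=0\}$. At a point $(x,y)$ of $\cZ$ near this segment we have $|x|^m\le C|y|$, hence $|\xi|\le C|y|$. It follows that $\delta\asymp|\xi|$ on the segment. There are thus boundedly many such balls for each dyadic size of $\delta$, and the claim follows from Lemma~\ref{lem:loj}.

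Apply Proposition~\ref{prop:split} with $4E/\eps$ in place of $E$. On a subspace of codimension $O(E)$ we get $E\int_D|u|^2d\omega\le\frac\eps4(\cE(u)+\|u\|^2)$. Together with the min-max principle on the strips, this gives for large $E$
\begin{equation}\label{eq:trunc}
N((1-\eps)\lambda)\le\sum_\Pi N^N(\Pi^E,\lambda)+CE,\qquad\sum_\Pi N^D(\Pi^E,\lambda)\le N(\lambda),\qquad \frac E2\le\lambda\le2E .
\end{equation}

\textit{Step 3, freezing $y$.}
Divide $(E^{-n_0},a')$ into $O(\log E)$ intervals $I$ whose endpoints have ratio at most $1+\rho$, where $\rho>0$ is small and fixed. Let $y_0\in I$, and choose $C_1$ so that $|z_j(y)|\le\frac12C_1y_0^{1/m}$ on $I$. For $y\in I$ let $\Psi(\cdot,y)$ be the piecewise affine homeomorphism that is the identity for $|x|\ge C_1y_0^{1/m}$ and sends the nodes $\operatorname{Re}z_j(y)$ to $\operatorname{Re}z_j(y_0)$. In the boxes around arcs $\Psi$ is the identity.

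Each of the functions $\operatorname{Re}(z_i-z_j)$ and $\operatorname{Im}z_j$ either vanishes identically or has logarithmic derivative $O(1/y)$. Hence
\[
\pa_x\Psi=1+O(\rho),\qquad|P_y(x)|=(1+O(\rho))\,|P_{y_0}(\Psi(x,y))| .
\]
Also $\pa_y\Psi=O(y^{1/m-1})$, and this derivative is supported where $P_y=O(y)$. So $|P_y\,\pa_y\Psi|=O(y^{1/m})$. The constant here depends only on the germ of $f$, so this quantity is small if the boxes were chosen small.

The map $(\Psi,y)$ sends $\Pi\cap\{y\in I\}$ onto $J_{y_0}\times I$. It transforms the energy and the norm into those of the frame $(\pa_x,P_{y_0}\pa_y)$, up to factors that we can take within $1\pm\eps/4$. For large $E$, Lemma~\ref{lem:semialg} applies to $(P_{y_0},J_{y_0},E)$. With \eqref{eq:sep} it gives
\[
N^N\big(\Pi\cap\{y\in I\},(1-2\eps)E\big)-C\sqrt E\le\frac{|I|}\pi\widetilde S(P_{y_0},J_{y_0},E)\le N^D\big(\Pi\cap\{y\in I\},(1+3\eps)E\big)+C\sqrt E .
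\]

\textit{Step 4, conclusion.}
Average the last inequalities over $y_0\in I$, and sum over $I$ and $\Pi$. By bracketing and \eqref{eq:trunc},
\begin{equation}\label{eq:sandwich}
N((1-3\eps)E)-CE\le\widetilde N_\eps(E):=\frac1\pi\sum_\Pi\int_{E^{-n_0}}^{a'}\widetilde S(P_y,J_y,E)\,dy\le N((1+3\eps)E)+CE .
\end{equation}
The function $\widetilde N_\eps$ is a finite sum of simple and double integrals of non-negative subanalytic functions. For fixed $E$ the integrands are bounded: $S_1$ by Step~3, and $1/|P_y|$ by the definition of $J_2$. Therefore $\widetilde N_\eps(E)\sim c_\eps E^{\alpha_\eps}\log^{k_\eps}E$, with $\alpha_\eps$ rational and $k_\eps\le2$.

By \eqref{eq:superlinear} the terms $CE$ in \eqref{eq:sandwich} are negligible. So $N(E)\asymp E^{\alpha_\eps}\log^{k_\eps}E$, and the pair $(\alpha_\eps,k_\eps)=(\alpha,k)$ does not depend on $\eps$. Moreover, the upper and lower limits of $N(E)/(E^\alpha\log^kE)$ lie between $c_\eps(1+3\eps)^{-\alpha}$ and $c_\eps(1-3\eps)^{-\alpha}$. Letting $\eps\to0$, we see that they coincide. The function $\widetilde N_\eps$ does not involve $A$. The remaining assertions follow from \eqref{eq:superlinear} and Theorem~\ref{thm:order}.
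\end{proof}

\subsection{The examples on the torus}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
We have $\cZ=\{\sin x=0\}$. The order is three at the four points where $\sin x=\sin y=0$, and one elsewhere on $\cZ$. Away from these points the Carnot-Carath\'eodory distance on $\cZ$ is locally comparable to $|y-y'|^{1/2}$, so $\cZ$ has Hausdorff dimension $2$. So does $\Omega$, which is Riemannian.

Outside neighbourhoods of the four points, $w_j\to0$ as in \eqref{eq:vsmall}, and the contribution to $\Sigma(E)$ is $O(\log E)$. Near each of them we use $\sin x$ and $\sin y$ as coordinates, and call them $x>0$ and $y$ again. Then
\[
|f|\asymp x\big((x-y^r)^2+y^{2s}\big),\qquad\delta\asymp\xi\asymp x^2\max(x,|y|^r)^2 .
\]
Where $x$ is much smaller or much larger than $|y|^r$, we have $|f|\asymp x\max(x,|y|^r)^2$ and $w_j\asymp x^2$. These balls contribute to $\Sigma(E)$ at most
\[
C\iint_{x>cE^{-1/2}}\frac{dx\,dy}{x\max(x,|y|^r)^2}\le CE^{1-1/(2r)} .
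\]
Where $x\asymp|y|^r$, we have $\delta\asymp|y|^{4r}$. The integral of $dx/|f|$ across this region is at most $C|y|^{-r-s}$, and it has this order for $y>0$. A slice of the region of height $|y|^{4r}$ meets a bounded number of Whitney balls. Hence $w_j\le C|y|^{3r-s}$ in this region, and for $y>0$ each slice meets a ball with $w_j\asymp y^{3r-s}$.

Therefore \eqref{eq:D} holds if and only if $s<3r$. In that case the contribution of this region to $\Sigma(E)$ is comparable to
\[
\int_{E^{-1/(3r-s)}}^1y^{-r-s}\,dy\asymp E^{(r+s-1)/(3r-s)},
\]
and this exponent is at least $1-1/(2r)$ because $s\ge r$. The proposition now follows from \eqref{eq:equiv} and Theorems~\ref{thm:order} and~\ref{thm:an}.
\end{proof}

\end{document}
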